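\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GHP}{d_{\mathrm{GHP}}}

\title{A uniform rate of convergence for random bipartite planar maps with arbitrary prescribed face degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the law of a uniform random bipartite planar map with prescribed face degrees, rescaled and viewed as a metric measure space, is a H\"older continuous function of its normalised degree sequence, up to a power of the mesh size. The exponent and the constant are universal, and no assumption is made on the degrees. Consequently these maps converge to their scaling limit at a polynomial rate in the Gromov--Hausdorff--Prokhorov distance, with or without macroscopic faces. Their distance to the Brownian sphere lies between two powers of the normalised largest degree. The proof rests on a bound, uniform in the degrees, on how often the distance to a typical vertex changes direction along a geodesic.
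\end{abstract}

\section{Introduction}

\subsection{Random planar maps as metric spaces}

Le Gall \cite{LG13} and Miermont \cite{Mie13} proved that large uniform quadrangulations, with their graph distance suitably rescaled, converge in distribution to the Brownian sphere. Marzouk \cite{Mar18} extended this to uniform bipartite maps with prescribed face degrees. He assumed that the empirical degree distribution converges together with its variance, and that the largest degree is small compared with the square root of the number of faces. In \cite{Mar22} he identified the correct scale for every degree sequence, and showed that the limit is the Brownian sphere exactly when no face is macroscopic.

When macroscopic faces are present, \cite{Mar24} gives convergence along subsequences and describes the distances to one typical point; see also Blanc-Renaudie \cite{BR22}. For Boltzmann maps with stable face degrees, the subsequential limits of Le Gall \& Miermont \cite{LGM11} were shown to be unique by Curien, Miermont \& Riera \cite{CMR}.

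None of these theorems comes with an error bound. We prove one that holds for all bipartite degree sequences at once.

\subsection{Main result and notation}

A \emph{degree sequence} is a list $\kk=(k_1\ge\dots\ge k_f)$ of positive integers with $k_1\ge2$. We set
\[\sigma^2=\sum_{i=1}^f k_i(k_i-1),\qquad \theta_i=k_i/\sigma\quad(i\le f),\qquad\theta_i=0\quad(i>f).\]
Let $M$ be a uniform rooted planar map with $f$ faces, of degrees $2k_1,\dots,2k_f$, and let $d$ be its graph distance. We write $\M_\kk$ for its vertex set with the distance $(3/(2\sigma))^{1/2}d$ and the uniform probability measure. The laws of two random compact metric measure spaces are compared by
\[\W(\mathsf X,\mathsf X')=\inf\E[\GHP(\mathsf X,\mathsf X')],\]
where $\GHP$ is the Gromov--Hausdorff--Prokhorov distance \cite{Mie09} and the infimum runs over couplings.

\begin{thm}\label{thm:main}
There are universal constants $\kappa>0$ and $C<\infty$ such that, for any two degree sequences $\kk$ and $\kk'$,
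\[\W(\M_\kk,\M_{\kk'})\le C\Big(\|\theta-\theta'\|_\infty+\frac1\sigma+\frac1{\sigma'}\Big)^\kappa.\]
\end{thm}

Let $\Theta$ be the set of non-increasing, non-negative sequences $\vartheta$ with $\sum_i\vartheta_i^2\le1$. It is the set of possible limits of $\theta$ as $\sigma\to\infty$.

\begin{thm}\label{thm:limit}
For each $\vartheta\in\Theta$ there is a random compact metric measure space $\mathcal M_\vartheta$ such that, for every degree sequence $\kk$ and every $\vartheta'\in\Theta$,
\[\W(\M_\kk,\mathcal M_\vartheta)\le C\big(\|\theta-\vartheta\|_\infty+1/\sigma\big)^\kappa
\qquad\text{and}\qquad
\W(\mathcal M_\vartheta,\mathcal M_{\vartheta'})\le C\|\vartheta-\vartheta'\|_\infty^\kappa.\]
\end{thm}

The proofs do not use the convergence of quadrangulations. Earlier limit theorems serve only to recognise some of the limits. By \cite[Theorems 2 and 3]{Mar22}, $\mathcal M_0$ is the Brownian sphere, and $\mathcal M_{(t,0,0,\dots)}$ is a rescaled Brownian disk for $0<t<1$ and a rescaled Brownian tree for $t=1$.

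\subsection{The Brownian regime and random degrees}

For the Brownian sphere, a power of $\theta_1=k_1/\sigma$ is the correct order of the error.

\begin{thm}\label{thm:brown}
There are universal constants $c,C>0$ such that, for every degree sequence,
\[c\,\max\big(\sigma^{-1/2},\theta_1^4\big)\le\W(\M_\kk,\mathcal M_0)\le C\,\theta_1^\kappa.\]
\end{thm}

This quantifies the main theorem of \cite{Mar18}, whose hypotheses imply $\theta_1\to0$, and both directions of the criterion of \cite{Mar22}. For $2p$-angulations with $f$ faces the upper bound is $Cf^{-\kappa/2}$, uniformly in $p\ge2$.

Theorem \ref{thm:limit} also applies to any random map which is uniform given its degrees, such as a size-conditioned Boltzmann map. If $\sigma\to\infty$ in probability and $\theta$ converges in law to a random $\vartheta$, then by Skorokhod's representation the rescaled map converges in law to the mixture $\mathcal M_\vartheta$.

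\subsection{Approach and organisation of the paper}

A pointed map is coded by a labelled tree, and its distance is a minimum over \emph{chains}, whose links are read from the labels. If two labelled trees are close, a chain can be copied from one to the other with a small error per link. So the task is to find almost optimal chains with few links. This gives one inequality between the two distances, and Le Gall's re-rooting argument \cite{LG13} gives the other.

A new link is needed when the distance to the base point changes direction along a geodesic. Miermont \cite{Mie13} showed that such points are polynomially rare in the Brownian sphere, using his bijection with several sources \cite{Mie09}. We follow this strategy, but count these points directly in a discrete map with arbitrary degrees. The count reduces to an estimate on a symmetric random walk, in which each scale contributes a gain for one of two reasons. If large faces matter at that scale, then the walk needs fewer steps to cross it. If they do not, then with positive probability a shortcut appears which contradicts the geodesic property. Shortcuts of this kind also appear in \cite{Mie13} and in the work of Mourichoux \cite{Mou}.

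We do not obtain the optimal exponent. Our $\kappa$ is very small, and the lower bound in Theorem \ref{thm:brown} shows that it cannot exceed $1/2$. We expect every $\kappa<1/2$ to be admissible for the Brownian sphere, but have not proved it. Faces of odd degree are not treated.

Section \ref{sec:trees} recalls the bijections. Section \ref{sec:spine} compares the cycles of a mobile with random walks; its technical proofs are in Appendices \ref{app:forest} and \ref{app:walk}. Section \ref{sec:chains} constructs the chains and Section \ref{sec:coupling} couples the labelled trees. The theorems are proved in Section \ref{sec:conclusion}.

\section{Maps and trees}\label{sec:trees}

The letters $c,C$ denote universal positive constants, and $C_q$ may depend on $q$. Collapsing the faces of degree $2$ preserves the metric measure space, yields a uniform map with the remaining degrees, and changes $\theta$ by at most $1/\sigma$. We therefore assume $k_f\ge2$. We number the faces and put
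\[a_i=k_i-1,\qquad n=\sum_ia_i,\qquad N=n+f.\]
The map has $n+2$ vertices and $N$ edges. Note that $N\le\sigma^2$, $\sigma\le n+1$ and $1\le\sum_i\theta_i^2\le2$.

\subsection{Labelled mobiles}

A \emph{bridge} of length $k$ is an integer sequence $b_0=0,b_1,\dots,b_k=0$ with increments at least $-1$. A uniform bridge is a random walk with step law $(2^{-x-2})_{x\ge-1}$, conditioned to be at $0$ at time $k$. It is centred and satisfies \cite{MM07,LGM11}
\begin{equation}\label{eq:bridge}
\E b_j^2=\frac{2j(k-j)}{k+1},\qquad\E|b_j-b_{j'}|^q\le C_q|j-j'|^{q/2},\qquad\E(\max b-\min b)^2\le Ck.
\end{equation}
The $j$-step probabilities of the walk satisfy $p_j(x)\le Cj^{-1/2}e^{-c|x|/\sqrt j}$ and $p_j(0)\ge cj^{-1/2}$. Summing over times gives
\begin{equation}\label{eq:local}
\frac1{k-1}\sum_{0<j<k}\P(b_j=\alpha)\le\frac C{\sqrt k},\qquad
\Gamma_k(\alpha,\beta):=\sum_{\substack{0<j,j'<k\\ j\ne j'}}\P(b_j=\alpha,b_{j'}=\beta)\le Cke^{-c(|\alpha|+|\beta|)/\sqrt k}.
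\end{equation}

A \emph{mobile} is a planar map with white vertices and with black vertices $1,\dots,f$ of degrees $k_1,\dots,k_f$, in which every edge joins the two colours. It is \emph{labelled} if its white vertices carry integers, defined up to a common shift, which form a bridge clockwise around each black vertex.

Take distinct vertices $z_1,\dots,z_q$ of $M$, the \emph{sources}, and integer \emph{delays} $\tau_1,\dots,\tau_q$, defined up to a common shift. Assume that $|\tau_i-\tau_j|$ is smaller than $d(z_i,z_j)$ and has the same parity, for $i\ne j$. Put $\ell=\min_i(d(z_i,\cdot)+\tau_i)$. The construction of Bouttier, Di Francesco \& Guitter \cite{BDG}, extended to several sources in \cite{Mie09} and \cite[Theorem 1]{BFG}, injectively associates with these data a labelled mobile with faces $F_{z_1},\dots,F_{z_q}$. It is bijective for $q=1$, and has the following properties.

\begin{itemize}
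\item[(B1)] The white vertices are the vertices of $M$ other than the sources, with labels $\ell$. On the vertices incident to $F_{z_i}$ we have $\ell=d(z_i,\cdot)+\tau_i$.
\item[(B2)] The edges of $M$ are arcs drawn inside the faces, one from each white corner to its \emph{successor}. This is the next corner along the face whose label is smaller by one, or the source if there is none. Iterating gives the \emph{successor path}, a geodesic to the source.
\item[(B3)] A successor path is leftmost: at each vertex it takes the first label-decreasing edge met when turning from the incoming edge in a fixed direction.
\end{itemize}
If $\mu$ is the least label on a contour interval between two white corners of a face, then their successor paths have merged by label $\mu-1$. Hence their vertices $w,w'$ satisfy
\begin{equation}\label{eq:merge}
d(w,w')\le\ell(w)+\ell(w')-2\mu+2.
\end{equation}

\subsection{Labelled trees and chains}

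With a single uniform source $\star$, the mobile is a tree. Root it at a uniform white corner and apply the bijection of Janson \& Stef\'ansson \cite{JS}, as in \cite[Section 2]{Mar18}. This gives a uniform plane tree $T$ whose internal nodes $1,\dots,f$ have $k_1,\dots,k_f$ children. The root has label $0$. The labels of the children of each node, relative to that node, form independent uniform bridges.

The $n+1$ leaves of $T$ are the vertices of $M$ other than $\star$. The nodes $u_0,\dots,u_N$ in lexicographical order correspond to the white corners in contour order, with corners $0$ and $N$ identified. The vertex $c_i$ of corner $i$ is the last leaf descending from $u_i$, and it has the same label $\ell(i)$ as $u_i$. We have $d(\star,c_i)=\ell(i)-\min\ell+1$ and, for $i\le j$,
\[d(c_i,c_j)\le D(i,j):=\ell(i)+\ell(j)-2\max\Big(\min_{[i,j]}\ell,\ \min_{[j,N]\cup[0,i]}\ell\Big)+2.\]
We extend $D$ by symmetry. A \emph{chain} from $x$ to $y$ with $K$ \emph{links} is a sequence of pairs $(i_1,j_1),\dots,(i_K,j_K)$ with $c_{i_1}=x$, $c_{j_l}=c_{i_{l+1}}$ and $c_{j_K}=y$. Its \emph{length} is $\sum_lD(i_l,j_l)$.

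We need a moment version of the tightness of the label process from \cite{Mar22,Mar24}.

\begin{lem}\label{lem:holder}
Let $H=1+\max_{i\ne j}\sigma^{-1/2}|\ell(i)-\ell(j)|\,(|i-j|/N)^{-1/5}$. Then $\E H^q\le C_q$ for every $q$. Moreover
\begin{equation}\label{eq:holder}
d(c_i,c_j)\le4H\sqrt\sigma\,(|i-j|/N)^{1/5}\qquad\text{and}\qquad\operatorname{diam}M\le5H\sqrt\sigma.
\end{equation}
\end{lem}

\begin{proof}
Group the integers $1\le l\le N$ according to the parent of $u_l$. This gives a uniform non-crossing partition with parts of sizes $k_i$ \cite{DZ}, whose law is invariant under rotations and reflections. The increments $\ell(l)-\ell(l-1)$ along a part are those of the corresponding bridge.

Let $I=(i,i+t]$ with $t\le N/2$, and let $\Lambda$ be the number of elements of $I$ whose part is not contained in $I$. Parts contained in $I$ contribute nothing to $\ell(i+t)-\ell(i)$. By \eqref{eq:bridge} and the Marcinkiewicz--Zygmund inequality,
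\[\E\big[|\ell(i+t)-\ell(i)|^q\bigm|T\big]\le C_q\Lambda^{q/2}.\]
The law of $\Lambda$ does not depend on $i$. We have $\Lambda\le\Lambda^-+\Lambda^+$, where $\Lambda^-$ and $\Lambda^+$ count the elements whose part extends to the left and to the right of $I$, and a reflection exchanges these two quantities. If $W$ is the {\L}ukasiewicz path of $T$, then $\Lambda^-=W(i)-\min_{[i,i+t]}W$. Averaging over $i$ and using the cycle lemma gives $\E\Lambda^p\le C_p\E\max_{l\le t}(-S_l)^p$, where $S$ is the walk whose steps are a uniform permutation of those of $W$.

We bound this as in \cite{AB}. The centred walk $\bar S_l=S_l+l/(N+1)$ has steps at least $-1$, with variance at most $v=\sigma^2/N$, and $v\ge1$. Hoeffding's comparison with sampling with replacement \cite[Theorem 4]{Hoe} gives $\E e^{-x\bar S_t}\le e^{tvx^2}$ for $x\ge0$. Doob's inequality for the martingale $\bar S_l/(N+1-l)$ then yields $\E\Lambda^p\le C_p(tv)^{p/2}$. Thus
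\[\E|\ell(i)-\ell(j)|^q\le C_q\sigma^{q/2}(|i-j|/N)^{q/4},\]
and Kolmogorov's criterion bounds the moments of $H$. Finally, \eqref{eq:holder} follows from $d\le D$ and $\sqrt\sigma\ge N^{1/4}$.
\end{proof}

\section{Spinal decompositions}\label{sec:spine}

\subsection{Counting mobiles by their core}

Consider a mobile with two or three faces. Remove its vertices of degree one repeatedly, then put back all the neighbours of the remaining black vertices. We call the result the \emph{core}. Write $h$ for its number of black vertices and $S$ for the sum of their degrees. The core has $S$ white corners, its \emph{slots}. The mobile is recovered by grafting a tree in each slot. We attribute each slot to the black vertex which precedes it along the face. The \emph{depth} of a grafted tree is its root label minus its least label.

Bridges on the black vertices of a core define labels exactly when the increments sum to zero around each cycle. We call this event \emph{closure}. Put
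\[\omega=\frac{S}{n(n+1)\cdots(n+h)}.\]

\begin{lem}\label{lem:count}
Take $q\in\{2,3\}$ distinct uniform sources in $M$. Fix an unlabelled core and a property $\mathcal A$ of labelled mobiles. The expected number of delay vectors whose mobile has this core and satisfies $\mathcal A$ is at most
\[n^{3-q}\,\omega\,\P(\text{closure and }\mathcal A).\]
Here all bridges are independent and uniform, and the grafted trees form a uniform forest of $S$ trees on the remaining black vertices.
\end{lem}

\begin{proof}
Let $\beta$ be the number of choices of all $f$ bridges. By the cycle lemma there are $N!/(n+1)!$ trees $T$. So the numbers of unrooted maps with two and with three distinct marked vertices are $\beta(N-1)!/n!$ and $\beta(N-1)!/(n-1)!$. The grafted forest has $N$ nodes, of which $n+h$ are leaves, so it can be chosen in $S(N-1)!/(n+h)!$ ways. The claim follows from injectivity.
\end{proof}

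A path which enters a black vertex $i$ can leave it through $a_i$ \emph{exits}. The same count shows that, in the one-source mobile, the black vertices on the path between two distinct uniform white vertices have law
\[\nu(i_1,\dots,i_h)=\omega\,a_{i_1}\cdots a_{i_h},\]
and that the exits are uniform. Under $\nu$ the sequence is a Markov chain: after $h$ steps it stops with probability $S/(n+h)$, or moves to a new vertex $i$ with probability $a_i/(n+h)$. Since $\sum_ia_i(e^{k_i/\sigma}-1)\le3\sigma$, the process $e^{S/\sigma}$, set to zero upon stopping, is a supermartingale once $S\ge3\sigma$. Hence
\begin{equation}\label{eq:tail}
\nu(S\ge y\sigma)\le e^{5-y}.
\end{equation}

\subsection{Comparison with a random walk}

Fix $L\ge2$. An \emph{independent depth} is a variable with tail $\min(1,C_0u^{-2})$, which is then replaced by $+\infty$ with probability $L^{-2}$. The universal constant $C_0$ is fixed by the next lemma, proved in Appendix \ref{app:forest}.

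\begin{lem}\label{lem:forest}
Suppose that $S\le L^2$, and let $\mathcal A$ be an event which is increasing in the $S$ depths. Then $S$ times its probability for the uniform labelled forest is at most $eL^2$ times its probability for i.i.d.\ independent depths.
\end{lem}

A \emph{block} is a black vertex with an entry, an exit $j$, its bridge $b$ started at the entry, and the depths in its slots. We set
\[\xi=b_j,\qquad\zeta=\max b-\min b+\text{largest depth}.\]
All labels in a block and its trees are at least the label of the entry minus $\zeta$.

In a \emph{random block}, the black vertex $I$ has law $(a_i/n)_i$, the exit and bridge are uniform, and the depths are i.i.d.\ independent depths. Exchanging entry and exit shows that $(\xi,\zeta)$ and $(-\xi,\zeta)$ have the same law. By \eqref{eq:bridge}, $\E[\xi^2\mid I]=k_I/3$. For i.i.d.\ random blocks put $X_t=\xi_1+\dots+\xi_t$. The typical time to move by $u$ is
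\[\Psi(u)=1/\E\min(1,k_I/u^2)\ge1.\]
Both $\Psi(u)$ and $u^2/\Psi(u)$ are non-decreasing. The next two lemmas are proved in Appendix \ref{app:walk}.

\begin{lem}\label{lem:walk}
For $u\ge1$ and $t\ge0$:
\begin{itemize}
\item[(a)] if $u\le2L$, then $\P(\zeta\ge u\mid I)\le Ck_I/u^2$ and $\P(\zeta\ge u)\le C/\Psi(u)$;
\item[(b)] $\sup_x\P(x\le X_t\le x+u)\le C\sqrt{\Psi(u)/(t+1)}$;
\item[(c)] $\P(X_1,\dots,X_t\ge0)\le C/\sqrt{t+1}$;
\item[(d)] if $u\le L$ and $\tau$ is a stopping time, then $\P(\max_{l\le\tau}\max(\zeta_l,|X_l|)\ge u)\le C\,\E[\tau]/\Psi(u)$.
\end{itemize}
\end{lem}

Given two sequences of blocks $A$ and $B$, let $\mathcal E(s,t)$ be the event that their first $t$ blocks satisfy the following two conditions. Both are increasing in the depths.
\begin{itemize}
\item[(R)] If $X^A$ becomes negative, then $\zeta^A_l\ge s$ for some step $l$ up to and including the first one at which it does.
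\item[(O)] There is no $u\ge1$ such that $X^A$ and $X^B$ both reach $(-\infty,-3u]$ by steps which all have $\zeta\le u$.
\end{itemize}

\begin{lem}\label{lem:key}
There is a universal $\eta\in(0,1/2]$ such that, for two independent sequences of i.i.d.\ random blocks, all $1\le s\le L$ and all $0\le t\le\Psi(L)$,
\[\P(\mathcal E(s,t))\le C\,(L/s)^{1-\eta}\,(t+1)^{-1/2}.\]
\end{lem}

\section{Geodesics in maps with few faces}\label{sec:chains}

For the rest of the paper, $\eps>0$ is smaller than a universal constant, and
\[\rho=\eps^{1/600},\qquad\lambda=\rho^{-\eta/10}.\]
A quantity is \emph{negligible} if it is at most $C_q\eps^q$ for every $q$. A degree sequence is \emph{coarse} if $k_f\ge\eps\sigma$. It then has $f\le2\eps^{-2}$ and $n\le2\sigma/\eps$. We only need chains for coarse sequences with very large $\sigma$, because in this regime exact ties between geodesics are rare.

\begin{prop}\label{prop:chain}
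Let $\kk$ be coarse, with $\sigma$ large enough in terms of $\eps$. Let $x,y$ be distinct uniform vertices other than $\star$. With probability at least $1-C/\lambda$, there is a chain from $x$ to $y$ with at most $C/(\lambda\rho)$ links and length at most $d(x,y)+C\sqrt\sigma/\lambda$.
\end{prop}

In this section we work under these assumptions, and $o(1)$ refers to $\sigma\to\infty$ with $\eps$ fixed. We write $z=\star$ and
\[r=\lceil\rho\sqrt\sigma\rceil,\qquad L=\lambda\sqrt\sigma.\]
Since $k_1\le L^2$, we have $\Psi(L)=\lambda^2n/\sigma$.

\subsection{Descending paths}

A path is \emph{descending} if the distance to $z$ decreases at each step.

\begin{lem}\label{lem:descend}
With probability $1-o(1)$, every descending path is a successor path after its first $r$ steps, and the geodesic from $x$ to $y$ is unique and avoids $z$.
\end{lem}

\begin{proof}
Call a vertex a \emph{junction} if it has several corners in the one-source mobile. There are at most $f$ junctions, with at most $2f$ corners in total, and they are determined by the unlabelled tree.

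Let $J=\lfloor\sigma^{1/4}\rfloor$. Any $J$ increments of a bridge of length $k\ge2J$ have density at most $\sup_xp_{k-J}(x)/p_k(0)\le C$ with respect to i.i.d.\ steps. So, given the unlabelled tree, the $J$ label increments which cyclically precede a given corner $i$ have density at most $C^f$. By recurrence of the walk, the probability that the $J$ preceding labels all exceed $\ell(i)$ is $o(1)$. Hence, with probability $1-o(1)$, each corner of a junction is reached only by successor paths started in the $J$ corners ending with it.

A vertex which is not a junction has at most one descending edge. So a descending path follows successors between consecutive junctions, and it meets no junction after its first $fJ\le r$ steps. This proves the first claim.

At most $2fJ=o(n)$ vertices have a descending path which meets a junction. The geodesic from a uniform vertex to $z$ is therefore unique with probability $1-o(1)$. As $x,y,z$ are exchangeable, the same holds from $x$ to $y$. By \eqref{eq:holder} this geodesic has $o(n)$ vertices with probability $1-o(1)$, so it avoids the uniform vertex $z$ with probability $1-o(1)$.
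\end{proof}

\subsection{Short paths}

\begin{lem}\label{lem:short}
Outside an event of negligible probability, the endpoints of any path of length at most $r$ which avoids $z$ are joined by a chain with at most $3\lambda$ links, each of length at most $18r$.
\end{lem}

\begin{proof}
Call a vertex $o\ne z$ \emph{good} if the one-source corners within distance $2r$ of $o$ can be split into at most $3\lambda$ classes with two properties: $D\le18r$ on each class, and a corner and its successor are in the same class whenever both are among these corners. If $d(o,z)\le6r$, one class suffices.

\emph{Step 1: a criterion.} Suppose that $d(o,z)>6r$ and take an integer $u\in(2r,3r]$. Consider the mobile with sources $o,z$ and labels $\ell=\min(\ell_o,\ell_z)$, where
\[\ell_o=d(o,\cdot),\qquad\ell_z=d(z,\cdot)-d(z,o)+2u.\]
Its core is a ring of blocks separating $F_o$ from $F_z$. White vertices on the cycle satisfy $\ell_o=\ell_z$, hence $\ell\ge u$. Call a block \emph{low} if it or one of its trees contains a label at most $0$. We claim that $o$ is good if at most $\lambda$ blocks are low.

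A vertex within distance $2r$ of $o$ has $\ell_o<\ell_z\le8r$, so it is not incident to $F_z$. Follow the one-source successor path from one of its corners, which by (B3) is a leftmost geodesic to $z$. Its first edge in $F_z$ starts at a vertex of the cycle. All the arcs of $F_z$ issued from that vertex decrease $\ell_z$, so the path takes the first of them. From then on it is the successor path in $F_z$. Indeed the latter decreases $\ell_z$, and at each of its vertices every edge which decreases $\ell_z$ also decreases $\ell$.

So the path enters $F_z$ through one designated corner of a vertex of the cycle. The designated corners cut the contour of $F_z$ into intervals, and each block meets at most three of them. If the interval between two consecutive designated corners has only positive labels, their successor paths reach the same corner of label $0$. Hence the paths considered leave the level $\ell_z=0$ through at most $3\lambda$ edges. These edges define the classes, and $D\le16r+2$ on each class. This proves the claim.

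\emph{Step 2: most vertices are good.} Let $\mathcal N$ be the number of steps $l$ with $\zeta_l\ge X_{l-1}+r$, for the walk of random blocks stopped when it leaves $[0,L]$. By symmetry and Lemma \ref{lem:walk}(b), the walk started in $[0,2w]$ is negative after $C\Psi(w)$ steps with probability at least $1/4$. It thus spends an expected time at most $C\Psi(w)$ in $[0,2w]$ before being stopped. Apply Lemma \ref{lem:walk}(a) and sum over $w=2^jr\le2L$. This gives $\E\mathcal N\le C\log(2L/r)$ from any starting point. By the Markov property, $\mathcal N/\log(2L/r)$ has an exponential tail, so $\P(\mathcal N>\lambda-1)$ is negligible.

Now let $o$ be uniform. Suppose that $\operatorname{diam}M\le L$ and that more than $\lambda$ blocks are low. Read the ring from a white vertex of least label on the cycle. The resulting walk stays in $[0,L]$, and each low block has $\zeta_l\ge X_{l-1}+r$. By \eqref{eq:local}, the last block achieves closure with conditional probability at most $Ck_f^{-1/2}$. By Lemmas \ref{lem:count} and \ref{lem:forest} and the bound $\omega\le Sn^{-h-1}$, the expected number of such $u$ is at most
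\[Ck_f^{-1/2}\big(n\,\nu(S>L^2)+fL^2\,\P(\mathcal N>\lambda-1)\big).\]
By \eqref{eq:tail}, this is $r$ times a negligible quantity. If $o$ is not good, then all $r$ values of $u$ are counted. So $\P(o\text{ is not good},\ \operatorname{diam}M\le L)$ is negligible.

\emph{Step 3: conclusion.} Outside a negligible event, $H\le\lambda/5$ and fewer than $\rho^7n$ vertices are not good. By \eqref{eq:holder}, the ball of radius $r$ around any vertex other than $z$ then contains the vertices of $\rho^6N/2$ consecutive corners. At least $\rho^7n$ of these vertices are distinct, so one of them is good.

Any path as in the statement therefore stays within distance $2r$ of a good vertex. List the two corners joined by each of its edges. Consecutive corners in this list are in the same class or at the same vertex. Jump from the first corner to the last one in its class, move to the next corner, and repeat. This gives a chain which uses each class at most once.
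\end{proof}

\subsection{Monotone runs along a geodesic}

Let $\mathcal U$ be the event that the geodesic $\gamma$ from $x$ to $y$ is unique and avoids $z$. A \emph{run} is a maximal segment of $\gamma$ on which $d(z,\cdot)$ is monotone. Let $R(s)$ be the number of runs of length at least $s$.

\begin{lem}\label{lem:runs}
For $1\le s\le r$, we have $\E[R(s);\mathcal U]\le C\lambda^6(L/s)^{1-\eta}$.
\end{lem}

\begin{proof}
Apart from the first and the last, each run has a lower endpoint $v$ inside $\gamma$, which is a local minimum of $d(z,\cdot)$ along $\gamma$. By symmetry it suffices to count those $v$ from which $d(z,\cdot)$ increases during $s$ steps towards $x$.

\emph{Step 1: the mobile.} Since $\gamma$ is unique, no neighbour of $v$ is closer than $v$ to two of the points $x,y,z$. In particular, none of these points lies on a geodesic from $v$ to another one. The delays $-d(v,x)$, $-d(v,y)$, $-d(v,z)$ are therefore admissible, and they give $\ell(v)=0$.

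An edge from $v$ towards $x$ is an arc issued from a corner of $v$. By (B2), this corner can only be in $F_x$. The same holds for $y$ and $z$, so $v$ is incident to all three faces. The cycles of the mobile thus form either a figure eight centred at $v$, or three branches from $v$ to a second branch point. In both cases the mobile determines $v$, up to two choices.

Cores without a black branch point are obtained by cutting a sequence of black vertices with exits into two or three pieces. By Lemma \ref{lem:count} and \eqref{eq:local}, they contribute at most $Cf^2k_f^{-1/2}=o(1)$. So assume that the second branch point is a black vertex $i$. Let $A$, $B$ and $G$ be the branches separating $F_x$ from $F_z$, $F_y$ from $F_z$, and $F_x$ from $F_y$ respectively. Read from $v$, they are sequences of $h_A,h_B,h_G\ge0$ blocks. Summed over the positions at which they enter $i$, the probability of closure given the branches is
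\[\Gamma_{k_i}\big(X^A_{h_A}-X^G_{h_G},\ X^B_{h_B}-X^G_{h_G}\big).\]

\emph{Step 2: three constraints.} A white vertex $w$ on $G$ satisfies $d(x,w)+d(w,y)=d(x,y)+2\ell(w)$, by (B1). Hence $X^G\ge0$.

Suppose that (R) fails, and let $w$ be the first white vertex of $A$ with a negative label. The labels along $F_x$ between $v$ and $w$ exceed $-s$. So the successor paths from $v$ and $w$ in $F_x$ share a vertex $w'$ of label $-s$. This is the vertex of $\gamma$ at distance $s$ from $v$ towards $x$. But
\[d(z,w')\le d(z,w)+d(w,w')=d(z,v)+2\ell(w)+s<d(z,v)+s,\]
which contradicts the choice of $v$.

Suppose that (O) fails for some $u$. Let $w_A,w_B$ be the first white vertices of $A$ and $B$ with labels at most $-3u$. The least label $\mu$ along $F_z$ between them, passing through $v$, exceeds $-4u$. By \eqref{eq:merge},
\[d(x,w_A)+d(w_A,w_B)+d(w_B,y)\le d(x,y)+2\ell(w_A)+2\ell(w_B)-2\mu+2<d(x,y),\]
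which is impossible. Therefore $\mathcal E(s,t)$ holds with $t=\lfloor\min(h_A,h_B)/2\rfloor$.

\emph{Step 3: the count.} Let $\bar h=\lambda\Psi(L)$. Since $\Gamma_k\le Ck$, the cores with $S>L^2$ or $h>\bar h$ contribute at most $Cf^2\,\nu(S>L^2\text{ or }h>\bar h)$. This is negligible, by \eqref{eq:tail} and because
\[\nu(S\le L^2,\ h>\bar h)\le\frac{L^2}n\sum_{\bar h<h\le f}e\,\big(\E e^{-k_I/L^2}\big)^h\le Cf\lambda^2e^{-\lambda/2}.\]
For the other cores we apply Lemmas \ref{lem:count} and \ref{lem:forest}, use $\omega\le Sn^{-h-1}$, and drop the requirement that the black vertices be distinct. Their contribution is at most
\begin{equation}\label{eq:sum}
\frac{CL^2}{n^2}\sum_{h_A,h_B,h_G\le\bar h}\E\Big[\mathbf 1_{\mathcal E(s,t)}\,\mathbf 1_{\{X^G\ge0\}}\sum_i\Gamma_{k_i}\big(X^A_{h_A}-X^G_{h_G},X^B_{h_B}-X^G_{h_G}\big)\Big],
\end{equation}
where all the blocks are now i.i.d.

Condition on $G$ and on the first $t$ blocks of $A$ and $B$. By \eqref{eq:local} and Lemma \ref{lem:walk}(b), the sum over $i$ has conditional expectation at most
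\[\frac C{\sqrt{(h_A+1)(h_B+1)}}\sum_ik_i\Psi(\sqrt{k_i})\le\frac{Cn\log(2f)}{\sqrt{(h_A+1)(h_B+1)}},\]
where we used $1/\Psi(\sqrt{k_i})\ge\P(k_I\ge k_i)\ge ia_i/n$. Next, Lemma \ref{lem:walk}(c) bounds $\P(X^G\ge0)$ by $C(h_G+1)^{-1/2}$. Since $t\le\lambda\Psi(L)$ and $\mathcal E(s,t)$ decreases with $t$, Lemma \ref{lem:key} gives
\[\P(\mathcal E(s,t))\le C\sqrt\lambda\,(L/s)^{1-\eta}(t+1)^{-1/2}.\]
Summing over $h_A,h_B,h_G$, we bound \eqref{eq:sum} by
\[C\sqrt\lambda\,\log(2f)\log(2\bar h)\,\frac{L^2\bar h}n\,(L/s)^{1-\eta}.\]
Finally $L^2\bar h/n=\lambda^5$, and both logarithms are at most $C\log(1/\eps)\le C\lambda^{1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
Let $Q=r^{-1}\sum_{s\le r}R(s)$. By Lemma \ref{lem:runs} and the identity $\rho^\eta=\lambda^{-10}$, we have $\E[Q;\mathcal U]\le C\lambda^{-3}\rho^{-1}$. So with probability at least $1-C/\lambda$, the conclusions of Lemmas \ref{lem:descend} and \ref{lem:short} hold and $Q\le\lambda^{-2}\rho^{-1}$.

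There are at most $Q$ runs longer than $r$. Each consists of its top $r$ steps and a successor path, and the latter is a single link which overestimates its length by at most $2$. The other runs have total length at most $rQ$ and form at most $Q+1$ segments of $\gamma$. Thus $\gamma$ is made of at most $Q$ successor paths and at most $3Q+1$ paths of length at most $r$. Applying Lemma \ref{lem:short} to the latter gives the required chain.
\end{proof}

\section{Coupling of labelled trees}\label{sec:coupling}

Let $m=\lceil\eps^{-1/40}\rceil$, so that $m^{-1/15}\le\rho$. We mark $m$ distinct uniform leaves $v_1,\dots,v_m$ of $T$. A \emph{clade} is a non-empty set of the form $\{a:v_a\text{ descends from }u\}$, where $u$ is a node.

\begin{prop}\label{prop:coupling}
Suppose that $\sigma,\sigma'\ge1/\eps$ and $\|\theta-\theta'\|_\infty\le10\eps$. The two marked labelled trees can be coupled so that, with probability at least $1-C\rho$, the marks appear in the same lexicographical order, the clades are the same, and
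\[\max_{a\le m}\big|\ell(v_a)/\sqrt\sigma-\ell'(v'_a)/\sqrt{\sigma'}\big|\le\rho.\]
\end{prop}

\begin{proof}
We use the line-breaking construction of Foata and Fuchs in continuous time; see \cite{CP,BR21,ABDMM}. Number all the leaves at random, and write $(i,j)$ for the edge from node $i$ to its $j$-th child. List the edges on the path from the root to leaf $1$, then the new edges on the path to leaf $2$, and so on. Call an entry a \emph{repeat} if its node has appeared before. Each edge leads to the node of the next entry, unless that entry is a repeat or the list ends, in which case it leads to the next leaf. So the list determines the tree. There are $N!$ trees with numbered leaves, hence the list is a uniform permutation of the edges.

We generate it by giving the edges i.i.d.\ uniform arrival times in $[0,\sigma]$. Fix a horizon $X\in[1,\sigma]$. The number of repeats before $X$ is a sum of independent variables, one for each node, whose means and variances are of order $\min(\theta_iX,\theta_i^2X^2)$. Its mean is thus at least $cX$. For $X=Cm$, Chebyshev's inequality shows that there are at least $m$ repeats with probability $1-O(1/m)$. We only consider arrivals before $X$.

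Let $\delta=\eps^{1/4}$. In both trees, call $i$ \emph{big} if $\theta_i>\delta$ and \emph{small} otherwise. There are at most $2\delta^{-2}$ big indices, and their $\theta_i$ sum to at most $2/\delta$. Put $\theta_0^2=\sigma^{-2}\sum_{i\text{ small}}k_ia_i$ and define $\theta_0'$ likewise. Then $|\theta_0^2-\theta_0'^2|\le C\eps/\delta$. Below, all labels are divided by $\sqrt\sigma$ or $\sqrt{\sigma'}$.

\emph{Big nodes.} The arrivals of node $i$ are within total variation $k_i(X/\sigma)^2$ of a Poisson process of rate $\theta_i$ with positions $j=\lceil k_iU\rceil$, where the $U$'s are i.i.d.\ uniform on $[0,1]$. So we can use the same times and the same $U$'s in both trees, outside an event of probability $CX^2\eps^{1/2}$.

By the strong approximation of Dimitrov \& Wu \cite{DW}, a uniform bridge of length $k\ge2$ can be coupled with a Brownian bridge $\mathbf b$ so that $\E\sup_t|b_{\lceil kt\rceil}-\sqrt{2k}\,\mathbf b_t|\le C\log k$. Use the same $\mathbf b$ for node $i$ in both trees. The label increments along two corresponding edges then differ by at most $C\eps^{2/5}$ in mean. The total over all big arrivals is at most $CX\eps^{1/8}$ in mean.

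\emph{Small nodes with several arrivals.} With probability $1-O(X^3\delta)$, no small node has three arrivals. For a small node with two arrivals, record the two times and which edge is on the left. Such a node $i$ occurs with probability $\binom{k_i}2(X/\sigma)^2(1+O(X\delta))$. By Poisson approximation, the records are within total variation $CX^3\delta$ of a Poisson process of intensity $\theta_0^2$ on $\{0<t<t'<X\}$, with fair left/right signs. So they too can be made equal in both trees, outside an event of probability $CX^3\delta$. The label increments along these edges have total absolute value at most $CX^2\sqrt\delta$ in mean.

When all these data agree, the order of the marks and the clades agree.

\emph{Small nodes with one arrival.} Condition on the data above. Each remaining small node independently has one arrival, at a uniform time and position, with probability $\theta_iX+O(\theta_i^2X^2)$. Replace the number of such arrivals, for every small node, by a Poisson variable of mean $\theta_iX$. This adds or removes $O(X^2)$ label increments on average, each of mean absolute value $O(\sqrt\delta)$.

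The cumulative sum of the increments then becomes a centred compound Poisson process $Y$, independent of the conditioning. By \eqref{eq:bridge}, its variance per unit time is $\theta_0^2/3$, and the third absolute moment of its jump measure is at most $C\sqrt\delta\,\theta_0^2$. Esseen's $L^1$ bound \cite{Ess58} says that a sum of i.i.d.\ centred variables $\chi$ is within Wasserstein distance $C\E|\chi|^3/\E\chi^2$ of the Gaussian with the same variance. So each increment of $Y$ is within $C\sqrt\delta$ of the corresponding Gaussian.

Cut $[0,X]$ at the arrival times of the nodes with at least two arrivals. This gives $O(X^2)$ intervals on average. On each, we couple the increments of $Y$ and $Y'$ to within $C\sqrt\delta+C\sqrt{X\eps/\delta}\le C\sqrt\delta$ in mean.

The ancestral line of a mark consists of some edges of the first two kinds, and of all the edges of the third kind in some of these intervals. The choices are the same in both trees. So, on the event that the data agree, the largest label error has mean at most $CX^2\eps^{1/8}\le C\rho^2$. Markov's inequality concludes the proof.
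\end{proof}

\section{Convergence of random maps}\label{sec:conclusion}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eps=\|\theta-\theta'\|_\infty+1/\sigma+1/\sigma'$. By \eqref{eq:holder} we may assume that $\eps$ is small.

We first build a coarse sequence close to both $\kk$ and $\kk'$. Keep those numbers $a_i/\sigma$ which are at least $2\eps$, and append copies of $2\eps$ as long as the sum of squares is at most $1$. Rescale the list so that this sum equals $1$, multiply it by a large number and round up. The resulting sequence $\kk^*$ is coarse, $\sigma^*$ is as large as we wish, and $\theta^*$ is within $10\eps$ of both $\theta$ and $\theta'$. By the triangle inequality, it suffices to prove that $\W(\M_\kk,\M_{\kk^*})\le C\lambda^{-1/25}$; the same argument applies to $\kk'$.

Couple the two trees by Proposition \ref{prop:coupling}. Stars refer to $\kk^*$, and a tilde denotes division by $\sqrt\sigma$ or $\sqrt{\sigma^*}$. Let $t_1<\dots<t_m$ be the lexicographical positions of the marks, and put $t_0=0$ and $t_{m+1}=N$.

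By the cycle lemma, the marked positions form a uniform $m$-subset of the $N+1$ nodes, up to a rotation. The marks also form a uniform $m$-subset of the leaves. By Hoeffding's inequality, outside a negligible event, both $t_j/N$ and the relative rank of the $j$-th mark among the leaves are within $Cm^{-1/3}$ of $j/m$, for all $j$. Let $\mathcal G$ be the event that this holds in both trees, together with the conclusion of Proposition \ref{prop:coupling}. Then $\P(\mathcal G^c)\le C\rho$. Put $\bar H=H+H^*$.

\emph{Step 1: copying chains.} Work on $\mathcal G$. By Lemma \ref{lem:holder}, all the rescaled labels on $[t_j,t_{j+1}]$ and on $[t_j^*,t^*_{j+1}]$ are within $C\bar H\rho$ of each other. For a corner $i$ of $M^*$, let $j\le m$ be the largest index with $t_j^*\le i$, and let $\psi(i)$ be the vertex $c_{t_j}$ of $M$. The inequality $d\le D$ in $M$ gives
\[\tilde d(\psi(i),\psi(i'))\le\tilde D^*(i,i')+C\bar H\rho.\]

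We claim that $\tilde d(\psi(i),\psi(i'))\le C\bar H\rho$ whenever $c_i^*=c^*_{i'}$. It suffices to treat the case where $u^*_{i'}$ is the last leaf descending from $u_i^*$ and $i<i'$. If no mark descends from $u_i^*$, then $\psi(i)=\psi(i')$. Otherwise the marks descending from it are the $p$-th to the $q$-th in lexicographical order, and $\psi(i)=c_{t_{p-1}}$, $\psi(i')=c_{t_q}$. Some node of $T$ has the same clade. Its position is in $[t_{p-1},t_p]$, that of its last leaf is in $[t_q,t_{q+1}]$, and these two corners belong to the same vertex of $M$. The claim follows from \eqref{eq:holder}.

Fix $a\ne b$ and apply these two bounds along the chain from $v_a^*$ to $v_b^*$ given by Proposition \ref{prop:chain}. With probability at least $1-C/\lambda$,
\[\tilde d(v_a,v_b)\le\tilde d^*(v_a^*,v_b^*)+C\bar H/\lambda.\]
The rescaled diameters are at most $5\bar H$, so the Cauchy--Schwarz inequality gives
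\begin{equation}\label{eq:onesided}
\E\big(\tilde d(v_a,v_b)-\tilde d^*(v_a^*,v_b^*)\big)_+\le C\lambda^{-1/2}.
\end{equation}

\emph{Step 2: re-rooting.} The vertices $\star,v_1,\dots,v_m$ are exchangeable, so $d(v_a,v_b)$ has the law of $d(\star,v_a)=\ell(v_a)-\min\ell+1$. The same holds in $M^*$. On $\mathcal G$, the two rescaled distances to the source differ by at most $C\bar H\rho$. Hence
\[\big|\E\tilde d(v_a,v_b)-\E\tilde d^*(v^*_a,v^*_b)\big|\le C\rho^{1/2}.\]
Together with \eqref{eq:onesided}, this shows that $\Phi_{ab}=|\tilde d(v_a,v_b)-\tilde d^*(v^*_a,v^*_b)|$ satisfies $\E\Phi_{ab}\le C\lambda^{-1/2}$.

\emph{Step 3: all pairs.} Let $w=\lambda^{-1/5}$, which is at least $m^{-1/3}$. On $\mathcal G$, moving $a$ and $b$ by at most $wm$ places in lexicographical order changes $\Phi_{ab}$ by at most $C\bar Hw^{1/5}$, by \eqref{eq:holder}. Averaging over these moves,
\[\E\Big[\max_{a,b}\Phi_{ab};\mathcal G\Big]\le Cw^{-2}\lambda^{-1/2}+Cw^{1/5}\le C\lambda^{-1/25}.\]
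This bounds the expected distance $\GHP$, on $\mathcal G$, between the two sets of marks with their uniform measures.

Finally, on $\mathcal G$ and for each $t\in(0,1]$, the leaf of rank $\lceil(n+1)t\rceil$ is within rescaled distance $C\bar H\rho$ of the $\lceil mt\rceil$-th mark. The source is adjacent to a leaf and has mass at most $1/\sigma$. So each map is within $C\bar H\rho$ of its set of marks for $\GHP$. The event $\mathcal G^c$ contributes at most $C\rho^{1/2}$. The theorem follows, with $\kappa=\eta/150000$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The construction of $\kk^*$ above, started from $\vartheta$ with $\eps\to0$, gives degree sequences with $\sigma\to\infty$ and $\theta\to\vartheta$. By Theorem \ref{thm:main}, the corresponding laws form a Cauchy sequence for $\W$. The Gromov--Hausdorff--Prokhorov space is Polish \cite{Mie09}, so they converge. We define $\mathcal M_\vartheta$ as the limit, and pass to the limit in Theorem \ref{thm:main}.
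\end{proof}

\subsection{The distance to the Brownian sphere}

\begin{proof}[Proof of Theorem \ref{thm:brown}]
The upper bound is Theorem \ref{thm:limit} with $\vartheta=0$, since $1/\sigma\le\theta_1$.

The Brownian sphere is connected, whereas distinct points of $\M_\kk$ are at distance at least $(3/(2\sigma))^{1/2}$. Every correspondence between them has at least this distortion, so $\W(\M_\kk,\mathcal M_0)\ge c\sigma^{-1/2}$.

For a metric measure space, let $V$ be the mean of $(d(z,x)-d(z,y))^2$ over three independent points. In the map, $d(\star,x)-d(\star,y)$ is the sum of the label increments along a path of law $\nu$. Its conditional variance is $S/3$. Therefore
\[\E V(\M_\kk)=\frac{\E_\nu S}{2\sigma}+O(1/\sigma).\]
To compute $\E_\nu S$, run the Markov chain in continuous time: vertex $i$ arrives at rate $a_i$, and the chain stops at rate $S$, at a time $\tau$. With $p=1-e^{-t}$, independence gives
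\[g(t):=\P(\tau>t)=\prod_ie^{-a_it}(1+a_ip),\qquad-\frac{g'(t)}{g(t)}=\sum_i\frac{k_ia_ip}{1+a_ip}.\]
Vertex $i$ arrives before $\tau$ with probability $\int_0^\infty a_ig(t)(1+a_ip)^{-1}\,dt$. Hence
\[\E_\nu S=\E\frac1{1-e^{-\tau}}=\E\frac1\tau+O(1).\]

The hazard rate of $\sigma\tau$ at $y$ is at most $\sum_i\sigma^{-2}k_ia_i\,y/(1+a_iy/\sigma)$. This is at most $y$, and at most $y-\theta_1^3y^2/8$ when $y\le1$. It follows that
\[\E\frac1{\sigma\tau}=\int_0^\infty\frac{\P(\sigma\tau\le y)}{y^2}\,dy\le\sqrt{\frac\pi2}-c\,\theta_1^3.\]
For large quadrangulations the hazard rate tends to $y$, and the integral tends to $\sqrt{\pi/2}$. By the moment bounds on the diameter, $\E V(\mathcal M_0)=\frac12\sqrt{\pi/2}$. Thus
\[\E V(\mathcal M_0)-\E V(\M_\kk)\ge c\,\theta_1^3-C/\sigma.\]

On the other hand, $|V(\mathsf X)-V(\mathsf X')|\le C(1+\operatorname{diam}\mathsf X+\operatorname{diam}\mathsf X')^2\GHP(\mathsf X,\mathsf X')$. By H\"older's inequality and Lemma \ref{lem:holder}, the difference above is at most $C\,\W(\M_\kk,\mathcal M_0)^{3/4}$. This gives the lower bound $c\theta_1^4$ when $\sigma\theta_1^3$ exceeds a large constant. Otherwise $\sigma^{-1/2}\ge c\theta_1^{3/2}\ge c'\theta_1^4$, and the first bound suffices.
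\end{proof}

\appendix

\section{Depths in a uniform forest}\label{app:forest}

\begin{proof}[Proof of Lemma \ref{lem:forest}]
Permute uniformly the steps of the {\L}ukasiewicz path of the forest; their sum is $-S$. Cutting at the hitting times of $-1,\dots,-(S-1)$ gives trees $T_1,\dots,T_{S-1}$. The remaining steps have a unique cyclic shift which codes a tree $T_S$. This produces each forest with probability proportional to the size of its last tree. Inserting $T_S$ at an independent uniform place among the others therefore produces the uniform forest.

Fix $l<S$ and condition on the labelled trees $T_1,\dots,T_{l-1}$. Let $Y$ be the path coding $T_l$, started at $1$ and stopped at $0$. The unused steps always have a negative sum, so $Y$ is a non-negative supermartingale. The sum of its squared increments is $\sigma(T_l)^2+1$, where $\sigma(T_l)$ is computed from the degrees of $T_l$.

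We argue as for Burkholder's weak-type inequality \cite{Bur}. For $y\ge1$, the path exceeds $y$ with probability at most $1/y$. Let $\varphi(x)=x(2y-x)$ for $x\le y$ and $\varphi(x)=y^2$ otherwise. This function is concave and non-decreasing, and
\[\varphi(x')\le\varphi(x)+\varphi'(x)(x'-x)-(x'-x)^2\mathbf 1_{\{x,x'\le y\}}.\]
So the squared increments of $Y$ within $[0,y]$ have expected sum at most $\varphi(1)\le2y$. It follows that $\P(\sigma(T_l)\ge y)\le3/y$.

Given its degrees, $T_l$ is a uniform labelled tree. By Lemma \ref{lem:holder}, its depth is at least $u$ with probability at most
\[C\,\E\min\big(1,\sigma(T_l)^2/u^4\big)\le C_0/u^2.\]
The depths of $T_1,\dots,T_{S-1}$ are thus dominated by i.i.d.\ variables with this tail, and we bound that of $T_S$ by $+\infty$.

This dominating law is the law of $S$ i.i.d.\ independent depths, conditioned on exactly one being infinite. The conditioning event has probability $SL^{-2}(1-L^{-2})^{S-1}\ge S/(eL^2)$, which proves the lemma.
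\end{proof}

\section{Estimates on the walk of blocks}\label{app:walk}

\begin{proof}[Proof of Lemma \ref{lem:walk}]
Claim (a) follows from \eqref{eq:bridge} and a union bound over the $k_I$ slots.

Given $I$, the variable $\xi$ has variance $k_I/3$ and fourth moment at most $Ck_I^2$. By the Paley--Zygmund inequality, $\E\min(1,\xi^2/u^2)$ is of order $1/\Psi(u)$. For symmetric steps, Esseen's inequality \cite{Ess68} bounds the probability in (b) by $C(t\,\E\min(1,\xi^2/u^2))^{-1/2}$. This gives (b).

In particular $\P(X_t=0)\le C/\sqrt t$. By symmetry and Sparre Andersen's identity \cite[XII.7]{Fel}, for $0<x<1$,
\[\sum_{t\ge0}x^t\,\P(X_1,\dots,X_t\ge0)=\exp\Big(\sum_{t\ge1}\frac{x^t}t\P(X_t\ge0)\Big)\le\frac C{\sqrt{1-x}}.\]
The coefficients on the left are non-increasing, which gives (c).

For (d), Wald's identity and (a) bound the probability that some $\zeta_l$ is at least $u$. Otherwise $X$ coincides with the martingale with steps $\xi_l\mathbf 1_{\{|\xi_l|<u\}}$. These have variance at most $Cu^2/\Psi(u)$, and Doob's inequality applies.
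\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Put
\[\Sigma(u)=u^2/\Psi(u)=\E\min(k_I,u^2),\qquad\chi(u)=u^\eta\,\Sigma(u)^{-1/2}=u^{\eta-1}\Psi(u)^{1/2}.\]
We reveal the blocks in stages, and say that the exploration is \emph{alive} as long as neither (R) nor (O) has been seen to fail. We keep track of a variable $Y\in[s,L]$ which, when smaller than $L$, bounds all the $\zeta_l$ and $|X_l|$ revealed so far. We shall choose $\eta$ so that $\chi(Y)\mathbf 1_{\{\text{alive}\}}$ is a supermartingale.

\emph{The first stage.} Let $t_0=\min(t,\lceil\Psi(s)\rceil)$. Reveal $A$ until it becomes negative or reaches time $t_0$. By Lemma \ref{lem:walk}(c), this takes at most $C\sqrt{t_0}$ steps on average. By (c) and (d),
\[\P(\text{alive})\le C(t_0+1)^{-1/2}+C\sqrt{t_0}/\Psi(s)\le C(t_0+1)^{-1/2}.\]
This proves the lemma if $t_0=t$, so assume that $t_0=\lceil\Psi(s)\rceil$.

Let $Y$ be the maximum of $s$ and of the revealed $\zeta_l$ and $|X_l|$, capped at $L$. By the last display for $w=s$, and by (d) for $s<w\le L$, we have $\P(\text{alive},Y\ge w)\le C\Psi(w)^{-1/2}$. Summing over $w=2^js$ gives, uniformly in $\eta\le1/2$,
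\begin{equation}\label{eq:first}
\E[\chi(Y);\text{alive}]\le Cs^{\eta-1}.
\end{equation}

\emph{The later stages.} Let $K\ge2$ be a large universal constant. Suppose that the current value $y$ of $Y$ is at most $L/K$, and put $u=Ky$.

If $\Sigma(u)>2\Sigma(y)$, we reveal nothing and set $Y=u$. Then $\chi(Y)\le K^\eta2^{-1/2}\chi(y)\le\chi(y)$, provided $\eta$ is small enough.

If $\Sigma(u)\le2\Sigma(y)$, we reveal $t_y=\lceil600K^2\Psi(y)\rceil$ further blocks of each walk. We let $Y$ be the maximum of $u$ and of all the revealed $\zeta_l$ and $|X_l|$, capped at $L$. We claim that (O) fails during this stage with probability at least some universal $p>0$.

Indeed, $\Psi(u)\ge K^2\Psi(y)/2$. By (a), for $K$ large, all the new blocks have $\zeta\le u$ with probability at least $c$. Given this event, the new steps are i.i.d., symmetric and bounded by $u$. To bound their variance from below, note that
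\[\Sigma(u)\ge\Sigma(y)+3y^2\,\P(k_I>4y^2),\qquad\text{whence}\qquad\E[k_I;k_I\le4y^2]\ge\tfrac23\Sigma(y).\]
When $k_I\le4y^2$, claim (a) and the Cauchy--Schwarz inequality give
\[\E[\xi^2;\zeta\le u\mid I]\ge k_I/3-Ck_I/K\ge k_I/4.\]
So each step has conditional variance at least $\Sigma(y)/6$, and the sum of $t_y$ steps has variance at least $100u^2$. By symmetry and the Paley--Zygmund inequality, this sum is at most $-5u$ with probability at least $c$. If this happens for both walks, they both end below $-3u$ and (O) fails. This proves the claim.

Next, for $2u\le w\le L$, claim (d) gives $\P(Y\ge w)\le C\Psi(y)/\Psi(w)$. A probability is at most its square root, so
\[\frac{\chi(w)}{\chi(y)}\,\P(Y\ge w)\le C(w/y)^{\eta-1}\le C(w/y)^{-1/2}.\]
Summing over dyadic $w$, we find a universal $K'\ge2K$ such that $\E[\chi(Y);Y\ge K'y]\le(p/2)\chi(y)$. Since $\Sigma$ is non-decreasing, we also have $\chi(Y)\le(Y/y)^\eta\chi(y)$. Therefore
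\[\E[\chi(Y);\text{alive}]\le\big((K')^\eta(1-p)+p/2\big)\chi(y)\le\chi(y)\]
when $\eta$ is a small enough universal constant.

\emph{Conclusion.} We stop as soon as $Y>L/K$, or when the next stage would make $t_0+\sum t_y$ exceed $t$. The number of stages is bounded, because $Y$ is multiplied by at least $K$ each time.

In both cases the final value satisfies $\Psi(Y)\ge ct$. In the first case, $\Psi(Y)\ge\Psi(L)/K^2\ge t/K^2$. In the second case, $\Psi(y)$ at least doubles at each stage which reveals blocks, so the sum $t_0+\sum t_y$, including the next stage, is at most $C\Psi(Y)$. As $Y\le L$, it follows that $\chi(Y)\ge cL^{\eta-1}\sqrt t$.

On $\mathcal E(s,t)$ the exploration is alive at the end. The supermartingale property and \eqref{eq:first} therefore give
\[cL^{\eta-1}\sqrt t\;\P(\mathcal E(s,t))\le Cs^{\eta-1},\]
which is the claim.
\end{proof}

\end{document}
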